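\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,tcolorbox}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\aHom}{aHom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\poly}{poly}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Test}{\mathsf{Test\_Word}}
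\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}

\title{Low Soundness Homomorphism Testing\\ for All Finite Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give one constant-query homomorphism test and analyze it, in the low-soundness regime, for every pair of finite groups $G,H$. If $f:G\to H$ is accepted with probability $\delta$, then an $\exp(-\poly(1/\delta))$ fraction of its graph lies in a subgroup of $G\times H$ of order $\poly(1/\delta)|G|$. No constant-query test can guarantee, for all pairs, that this subgroup is the graph of a homomorphism.

\medskip
Three consequences follow. (i) If $|G|$ has no small prime factor, the test gives agreement $\delta^{\Omega(1)}-o(1)$ with a homomorphism, for every $H$. (ii) We characterize the families of pairs of finite groups whose affine homomorphisms are testable with constantly many queries. (iii) The powers $Q^d$ of a finite group are testable against all targets exactly when $Q$ is perfect and has trivial Schur multiplier.

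\medskip
Earlier analyses in this regime were specific to particular families of groups. Ours uses no classification, and rests on property (T) for the automorphism group of a free group.
\end{abstract}

\section{Introduction}

A homomorphism test reads a few values of a function $f:G\to H$ between finite groups and tries to decide whether $f$ is related to a homomorphism. The first such test, due to Blum, Luby and Rubinfeld (BLR)~\cite{BLR}, checks that $f(xy)=f(x)f(y)$ for random $x,y$. This paper asks what a constant number of queries can certify when $G$ and $H$ are arbitrary and the acceptance probability is small.

Write $\agr(f,\phi)=\Pr_{x\in G}[f(x)=\phi(x)]$. Besides $\Hom(G,H)$ we consider $\aHom(G,H)$, the set of \emph{affine homomorphisms} $x\mapsto\phi(x)h$ with $\phi\in\Hom(G,H)$ and $h\in H$. The latter is the homomorphism code studied in list decoding~\cite{BBW}.

\begin{definition}
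A set $\mathcal C$ of functions $G\to H$ is \emph{$(q,\delta,\ep(\delta))$-testable} if some non-adaptive test with $q$ queries has these properties.
\begin{itemize}
\item (Completeness) Every member of $\mathcal C$ is accepted with probability $1$.
\item (Soundness) For every $\delta>0$, each $f$ accepted with probability at least $\delta$ has agreement at least $\ep(\delta)$ with a member of $\mathcal C$.
\end{itemize}
A family of pairs $(G,H)$ is \emph{testable} if one integer $q$ and one positive function $\ep$ work for $\aHom(G,H)$ throughout the family.
\end{definition}

\paragraph{High Soundness Regime} For $\delta$ near $1$ the groups play no role. Ben-Or, Coppersmith, Luby and Rubinfeld~\cite{BCLR} proved that the BLR test is sound for all $G,H$ once $\delta>7/9$. A recent extension to online adversaries is~\cite{KMNR}.

\paragraph{Low Soundness Regime} For small $\delta$, the known results go family by family. Maps $\F_p^d\to\F_p$ were treated in~\cite{HW,Kiwi}. Samorodnitsky~\cite{Sam} treated maps $\F_p^d\to\F_p^{d'}$ for fixed $p$, with $\ep=\exp(-\poly(1/\delta))$. This bound became polynomial with the proof of Marton's conjecture~\cite{GGMT,GGMT2}. Mittal and Roy~\cite{MR} posed the problem of identifying the testable pairs. They gave tests for cyclic groups, for characters, and for (inner) automorphisms of several non-abelian families. Results for general groups with unitary targets, such as~\cite{GH}, measure distance in the Hilbert--Schmidt norm and do not give exact agreement.

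\paragraph{Issues with General Groups} If $G$ has a bounded generating set, one can query the generators and one random point, and the acceptance probability is then an agreement. The difficulty lies with groups that need many generators, and it has two sources. First, BLR accepts functions on large cyclic groups that are far from every homomorphism~\cite{BCLR}. Second, a section of a non-split central extension can look like a homomorphism on many small subgroups. We show that a better test removes the first obstruction, and that no test removes the second.

\subsection{Our Contribution}

Throughout, $k$ is an absolute constant, fixed in Section~\ref{sec:prelim}. The test makes $3k+4$ queries.

\begin{tcolorbox}[colframe=teal,colback=white,title={$\Test(f)$}]
\begin{itemize}
\item Sample $x_1,\dots,x_k,z,c$ uniformly and independently from $G$. Sample $y$ uniformly from the subgroup $\langle x_1,\dots,x_k\rangle$.
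\item Query $f$ at $z$, $c$, $cz$, $yz$, and at $x_i$, $x_iz$, $cx_iz$ for each $i\in[k]$.
\item Accept if and only if some homomorphism $G\to H$ matches all the answers.
\end{itemize}
\end{tcolorbox}

This is an instance of the meta-test of~\cite{MR}, with a query distribution that does not depend on $H$. Completeness is immediate. We are concerned only with query complexity.

\subsubsection{Testing over Arbitrary Groups}

Let $\pi:G\times H\to G$ be the projection. A homomorphism is the same thing as a subgroup of $G\times H$ that $\pi$ maps bijectively onto $G$. We relax both halves of this condition.

\begin{definition}
An \emph{$M$-virtual homomorphism} is a subgroup $U\le G\times H$ with
\[
[G:\pi(U)]\le M\qquad\text{and}\qquad |U\cap\ker\pi|\le M .
\]
It is \emph{$\ep$-roundable} if some $\phi\in\Hom(G,H)$ has $(x,\phi(x))\in U$ for at least $\ep|G|$ elements $x$.
\end{definition}

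Thus $U$ describes a homomorphism from a subgroup of index at most $M$ in $G$ to a quotient $H_1/H_0$, where $H_0\trianglelefteq H_1\le H$ and $|H_0|\le M$.

\begin{theorem}[Main theorem]\label{thm:main}
There is an absolute constant $C$ with the following property. Let $G,H$ be finite groups and let $f:G\to H$ pass $\Test$ with probability at least $\delta$. Put $M=\exp((2/\delta)^C)$. Then there is an $M$-virtual homomorphism $U$ with
\[
|U|\le(2/\delta)^C|G|\qquad\text{and}\qquad \Pr_{x\in G}\big[(x,f(x))\in U\big]\ge 1/M .
\]
\end{theorem}

We prove a stronger form, Theorem~\ref{thm:list}, in which a bounded list of subgroups accounts for nearly all of the acceptance probability. In the absence of small primes, the list consists of true homomorphisms and the agreement becomes polynomial.

\begin{theorem}[Groups without small primes]\label{thm:primes}
Let $G$ be a finite group whose order has no prime factor below $p$, and let $H$ be any finite group. Then $\Hom(G,H)$ is $\big(3k+4,\,\delta,\,\delta^{1/(k-1)}-o_p(1)\big)$-testable. The error term tends to $0$ as $p\to\infty$, uniformly in $G$, $H$ and $\delta$.
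\end{theorem}

This covers all $p$-groups at once. For comparison, the test of~\cite{MR} for inner automorphisms of an extraspecial group of order $p^r$ makes more than $r$ queries.

\subsubsection{Characterizing the Testable Families}

Say that a tuple $(z_1,\dots,z_q)\in G^q$ \emph{fits} a set $W\subseteq G\times H$ if some $\psi\in\aHom(G,H)$ has $(z_i,\psi(z_i))\in W$ for all $i$. The next theorem says that a family is testable as soon as it is testable against unions of a few cosets. Its condition involves only subgroups and homomorphisms.

\begin{theorem}[Characterization]\label{thm:char}
A family of pairs of finite groups is testable if and only if there are $q\ge1$ and a function $\ep':\mathbb N\to(0,1]$ such that each pair $(G,H)$ in the family has a distribution $\cD$ on $G^q$ with the following property.
\begin{quote}
$(\ast)$\ Let $U$ be an $M$-virtual homomorphism and let $W$ be a union of at most $M$ left cosets of $U$. If a tuple drawn from $\cD$ fits $W$ with probability at least $1/M$, then $U$ is $\ep'(M)$-roundable.
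\end{quote}
\end{theorem}

For direct powers we can decide this condition completely.

\begin{theorem}[Direct powers]\label{thm:powers}
Let $Q$ be a finite group. The family of all pairs $(Q^d,H)$, with $d\ge1$ and $H$ finite, is testable if and only if $Q$ is perfect and has trivial Schur multiplier. If it is not testable, then no $q$ and positive $\ep$ work for $\Hom(Q^d,H)$ throughout the family either.
\end{theorem}

So the powers of $\mathrm{SL}_2(5)$ are testable against all targets, while those of $A_5$ and of $\Z_2$ are not. In particular, virtual homomorphisms cannot be replaced by true ones in Theorem~\ref{thm:main}, whatever the test.

\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
\toprule
Result & $G$ & $H$ & Conclusion\\
\midrule
Theorem~\ref{thm:main} & any & any & virtual homomorphism\\
Theorem~\ref{thm:primes} & no small prime divides $|G|$ & any & homomorphism\\
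Theorem~\ref{thm:powers} & $Q^d$, $Q$ perfect, trivial multiplier & any & affine homomorphism\\
Theorem~\ref{thm:powers} & $Q^d$, any other $Q$ & suitable & no constant-query test\\
\bottomrule
\end{tabular}
\caption{What a constant number of queries certifies.}
\end{table}

\begin{remark}
We do not claim that the exponential bound in Theorem~\ref{thm:main} is optimal. It has the shape of Samorodnitsky's original bound, and is weaker than what is now known for vector spaces over a fixed field. The number of queries is also large, since our $k$ is in the hundreds.
\end{remark}

\subsection{Technical Overview}

\paragraph{Many small subgroups} Let $X$ be the graph of $f$. The queries $x_1,\dots,x_k$ give $k$ points of $X$, which generate a subgroup $\Lambda$ of $G\times H$. The query $yz$ shows that many cosets of $\Lambda$ have a sizeable fraction of their elements in $X$. This is the property that the cyclic counterexamples to BLR lack. The remaining queries let us pass to a part of $X$ with small difference set. For this we use dependent random choice, as in the Balog--Szemer\'edi--Gowers theorem~\cite{Gowers,Tao}.

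\paragraph{A common almost invariant vector} Each $\Lambda$ fixes a function on $G\times H$ that is a convolution. Following Croot and Sisask~\cite{CS}, we approximate this function from a bounded sample. Many of the subgroups share a sample, so they all nearly fix one vector $v$ of small support.

\paragraph{Gluing} The main step shows that many of these subgroups lie in a single small subgroup. Approximate groups have a general structure theory~\cite{Hru,BGT}, but it gives no effective bounds, and we do not use it. We use instead that $\Aut(F_k)$ acts on $k$-tuples without changing the subgroup they generate. We choose a distribution on tuples that maximizes an entropy functional, an idea that recalls~\cite{GGMT}. The second derivative at the maximum bounds correlations between different orbits. Property (T) for $\Aut(F_k)$~\cite{KKN} bounds correlations within an orbit; its relevance to generating tuples was observed by Lubotzky and Pak~\cite{LP}. Together, these bounds verify the spectral criterion of \.Zuk~\cite{Zuk}. The entries of our tuples therefore form an expanding generating set of some subgroup $U$. Since they nearly fix $v$, the subgroup $U$ is small.

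\subsection{Outline}

Section~\ref{sec:test} extracts the small subgroups from the test, and Section~\ref{sec:vector} finds the common vector. Section~\ref{sec:glue} proves the gluing theorem and Theorem~\ref{thm:main}. Sections~\ref{sec:primes}, \ref{sec:char} and~\ref{sec:powers} prove Theorems~\ref{thm:primes}, \ref{thm:char} and~\ref{thm:powers}.

\subsection{Prelims}\label{sec:prelim}

Let $F_k$ be the free group with basis $a_1,\dots,a_k$, and let $\SAut(F_k)$ be the preimage of $\mathrm{SL}_k(\Z)$ in $\Aut(F_k)$. A \emph{transvection} replaces one $a_i$ by $a_ia_j^{\pm1}$ or $a_j^{\pm1}a_i$, where $j\ne i$, and fixes the other basis elements. The one deep result we use is the following bound on Kazhdan constants.

\begin{theorem}[Kaluba, Kielak and Nowak~\cite{KKN}]\label{thm:kkn}
There is $c_0>0$ such that the following holds for all $k\ge9$. In a unitary representation of $\SAut(F_k)$ with no non-zero invariant vector, every vector $w$ satisfies $\|sw-w\|\ge c_0k^{-1/2}\|w\|$ for some transvection $s$.
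\end{theorem}

Fix an integer $k\ge\max(9,\,6+12/c_0^2)$. All constants $C$, $C_1$ and $O(1)$ in Sections~\ref{sec:test}--\ref{sec:primes} depend only on $k$.

\begin{fact}[Central extensions~\cite{Brown}]\label{fact:central}
A normalized $2$-cocycle $\omega:G\times G\to\F_p$ defines a central extension of $G$, namely $G\times\F_p$ with product $(x,s)(y,t)=(xy,s+t+\omega(x,y))$. It splits over a subgroup exactly when the restriction of $\omega$ to that subgroup is a coboundary. If $Q$ is perfect with Schur multiplier $H_2(Q)$, then $H_2(Q^d)\cong H_2(Q)^d$, and $H^2(Q,A)\cong\Hom(H_2(Q),A)$ for every trivial module $A$.
\end{fact}

\noindent\textbf{Notation} Put $\Gamma=G\times H$ and $n=|G|$. For the function $f$ being tested, write $\hat x=(x,f(x))$ and $X=\{\hat x:x\in G\}$. In a run of the test, $g$ denotes the tuple $(\hat x_1,\dots,\hat x_k)\in X^k$. For any $g\in\Gamma^k$, let $\Lambda_g$ be the subgroup generated by its entries. The group $\Gamma$ acts on real functions by $(\gamma v)(x)=v(\gamma^{-1}x)$, and norms of functions on $\Gamma$ use counting measure. Shannon entropy is written $\Ent$.

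\section{From the Test to Small Subgroups}\label{sec:test}

Suppose a run accepts. Then $\Lambda_g$ lies in the graph of a homomorphism, so $\pi$ maps it bijectively onto $\langle x_1,\dots,x_k\rangle$. Let $\tilde y\in\Lambda_g$ be the element above $y$. Acceptance implies
\begin{equation}\label{eq:accept}
\hat c\hat z\in X,\qquad g_i\hat z\in X,\qquad \hat cg_i\hat z\in X\quad(i\in[k]),\qquad \tilde y\hat z\in X .
\end{equation}

\begin{lemma}[Small subgroups]\label{lem:small}
Let $0<\eta\le1/2$, and let $\cT\subseteq X^k$ satisfy $\Pr[\text{accept and }g\in\cT]\ge\eta$. Then there are an integer $2\le K\le\eta^{-O(1)}$, a set $B\subseteq X$ and a set $\cT_1\subseteq\cT$ such that
\[
|B^{-1}B|\le Kn,\qquad |\cT_1|\ge n^k/K,
\]
and every $g\in\cT_1$ has a set $Z_g\subseteq B$ with
\[
|Z_g|\ge n/K,\qquad g_iZ_g\subseteq B\quad(i\in[k]),\qquad |\Lambda_gZ_g|\le Kn .
\]
\end{lemma}

\begin{proof}
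Put $\tau=\eta/(16(k+1))$ and $K=\lceil\tau^{-5}\rceil$. For $c\in G$ let $A_c=\{a\in X:\hat ca\in X\}$. Call a pair $(a,b)\in X^2$ \emph{rare} if fewer than $\tau^2n$ elements $c$ have $a,b\in A_c$. If $|A_c|<3\tau n$, put $B_c=\emptyset$. Otherwise let $B_c$ consist of those $a\in A_c$ that form a rare pair with fewer than $\tau n$ elements of $A_c$.

We first bound $B_c^{-1}B_c$. Let $a,b\in B_c$. There are at least $\tau n$ elements $e\in A_c$ for which neither $(a,e)$ nor $(b,e)$ is rare. For each such $e$, there are at least $\tau^4n^2$ pairs $(c_1,c_2)$ with $a,e\in A_{c_1}$ and $b,e\in A_{c_2}$. Now
\[
a^{-1}b=(\hat c_1a)^{-1}(\hat c_1e)(\hat c_2e)^{-1}(\hat c_2b).
\]
The four bracketed elements lie in $X$, and given $a,b$ they determine $(c_1,e,c_2)$. So each element of $B_c^{-1}B_c$ accounts for at least $\tau^5n^3$ of the $n^4$ quadruples in $X^4$. Hence $|B_c^{-1}B_c|\le Kn$.

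Next, the expected number of rare pairs in $A_c\times A_c$ is at most $\tau^2n^2$. So for uniform $(c,a)\in G\times X$,
\[
\Pr[a\in A_c\setminus B_c]\le3\tau+\tau=4\tau .
\]
The pairs $(c,z)$ and $(c,x_iz)$ are each uniform in $G^2$. By~\eqref{eq:accept}, the probability that the test accepts while one of $\hat z,g_1\hat z,\dots,g_k\hat z$ lies outside $B_c$ is at most $4(k+1)\tau=\eta/4$.

When $\pi$ is injective on $\Lambda_g$, the element $\tilde y$ is uniform in $\Lambda_g$ given $(g,z,c)$. So the probability that the test accepts while $|\Lambda_g\hat z\cap X|<(\eta/4)|\Lambda_g|$ is also at most $\eta/4$. Therefore, with probability at least $\eta/2$ over $(g,z,c)$,
\begin{equation}\label{eq:good}
g\in\cT,\qquad \hat z,g_1\hat z,\dots,g_k\hat z\in B_c,\qquad |\Lambda_g\hat z\cap X|\ge(\eta/4)|\Lambda_g| .
\end{equation}

Fix $c$ for which this probability is at least $\eta/2$, and put $B=B_c$. Let $Z_g$ be the set of $\hat z$ satisfying~\eqref{eq:good}, and let $\cT_1=\{g:|Z_g|\ge\eta n/4\}$. By averaging, $|\cT_1|\ge\eta n^k/4$. The set $\Lambda_gZ_g$ is a disjoint union of cosets, each with at least an $\eta/4$ fraction of its elements in $X$. Thus $|\Lambda_gZ_g|\le4n/\eta$. Since $K\ge4/\eta$, all the bounds follow.
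\end{proof}

\section{A Common Almost Invariant Vector}\label{sec:vector}

Keep the notation of Lemma~\ref{lem:small}, and write $\Omega_g=\Lambda_gZ_g$. We first place all the sets $\Omega_g$ in one set of controlled size. The counting in the second half of the proof is that of~\cite[Section~4]{Tao}.

\begin{lemma}[A container]\label{lem:container}
There is a set $\Omega\subseteq\Gamma$ of size at most $K^{20K^2+1}n$ that contains $\Omega_g$ for every $g\in\cT_1$.
\end{lemma}

\begin{proof}
Let $S=\{\gamma\in\Gamma:|\gamma B\cap B|\ge n/K^4\}$ and $r=4K^2$. The set $S$ is symmetric and contains the identity. We take $\Omega=S^rB$.

Fix $g\in\cT_1$. Each $g_i$ lies in $S$, because $g_iZ_g\subseteq g_iB\cap B$. So $S\cap\Lambda_g$ generates $\Lambda_g$. Suppose some element of $\Lambda_g$ has length greater than $r$ in this generating set. The prefixes of even length of a shortest word for it include $t=2K^2$ elements $\ell_1,\dots,\ell_t$ with $\ell_i^{-1}\ell_j\notin S$ for $i\ne j$. The sets $\ell_jZ_g$ then meet pairwise in fewer than $n/K^4$ points. Their union has more than
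\[
\frac{tn}{K}-\frac{t^2}{2}\cdot\frac{n}{K^4}=2Kn-2n\ge Kn
\]
points and lies in $\Omega_g$, a contradiction. Hence $\Lambda_g\subseteq S^r$ and $\Omega_g\subseteq\Omega$.

To bound $|\Omega|$, fix an expression $w=b^{-1}s_1\cdots s_rb'$ for each $w\in B^{-1}S^rB$. Each $s_j$ can be written as $u_j(u_j')^{-1}$ with $u_j,u_j'\in B$ in at least $n/K^4$ ways. Each choice gives a factorization
\[
w=(b^{-1}u_1)\big((u_1')^{-1}u_2\big)\cdots\big((u_r')^{-1}b'\big)
\]
into $r+1$ elements of $B^{-1}B$. The factors determine $u_1,u_1',u_2,\dots$ in turn, so different choices give different factorizations. Therefore
\[
|\Omega|\le|B^{-1}S^rB|\le\frac{(Kn)^{r+1}}{(n/K^4)^r}=K^{5r+1}n. \qedhere
\]
\end{proof}

\begin{lemma}[A common vector]\label{lem:vector}
There are a non-zero function $v:\Gamma\to\mathbb R_{\ge0}$ with $|\supp v|\le32K^7n$, and a set $\cT_2\subseteq\cT_1$ with $|\cT_2|\ge\exp(-K^{O(1)})n^k$, such that
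\[
\ip{\ell v}{v}\ge\tfrac34\|v\|^2\qquad\text{for all }g\in\cT_2\text{ and }\ell\in\Lambda_g .
\]
\end{lemma}

\begin{proof}
For $g\in\cT_1$ define $w_g=\sum_{s\in\Omega_g}\one_{sB^{-1}}$. This function is fixed by $\Lambda_g$. Its squared norm counts the solutions of $sb^{-1}=s'(b')^{-1}$, equivalently $(s')^{-1}s=(b')^{-1}b$, with $s,s'\in\Omega_g$ and $b,b'\in B$. Restricting all four variables to $Z_g$ and applying Cauchy--Schwarz gives
\[
\|w_g\|^2\ge\frac{|Z_g|^4}{|B^{-1}B|}\ge\frac{n^3}{K^5}.
\]

Put $m=32K^7$. For $\vec s\in\Gamma^m$ let $v_{\vec s}=\sum_j\one_{s_jB^{-1}}$. If $\vec s$ is uniform in $\Omega_g^m$, then $v'=(|\Omega_g|/m)v_{\vec s}$ is an average of $m$ independent vectors with mean $w_g$. Hence
\[
\E\|v'-w_g\|^2\le\frac{|\Omega_g|^2|B|}{m}\le\frac{K^2n^3}{m}\le\frac{\|w_g\|^2}{32}.
\]
By Markov's inequality, at least half of the tuples $\vec s\in\Omega_g^m$ satisfy $\|v'-w_g\|\le\|w_g\|/4$. Call these \emph{good for $g$}. For a good tuple and $\ell\in\Lambda_g$,
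\[
\|\ell v'-v'\|\le\tfrac12\|w_g\|\le\tfrac23\|v'\|,\qquad\text{so}\qquad \ip{\ell v'}{v'}\ge\tfrac79\|v'\|^2 .
\]

Each $g\in\cT_1$ has at least $\frac12(n/K)^m$ good tuples, and all of them lie in $\Omega^m$. By Lemma~\ref{lem:container}, some $\vec s$ is good for at least a $\frac12K^{-(20K^2+2)m}$ fraction of $\cT_1$. Take $v=v_{\vec s}$, and let $\cT_2$ be the set of $g$ for which $\vec s$ is good.
\end{proof}

\section{Gluing the Subgroups}\label{sec:glue}

The following theorem holds in any finite group and makes no reference to the test.

\begin{theorem}[Gluing]\label{thm:glue}
Let $\Gamma$ be a finite group, let $v:\Gamma\to\mathbb R_{\ge0}$ be non-zero, and let $N\ge2|\supp v|$. Let $\cT\subseteq\Gamma^k$ have size $\rho N^k>0$, and suppose that $\ip{\ell v}{v}\ge\frac34\|v\|^2$ for all $g\in\cT$ and $\ell\in\Lambda_g$. Then there is a subgroup $U\le\Gamma$ with
\[
|U|\le N\qquad\text{and}\qquad|\cT\cap U^k|\ge\rho^2N^k .
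\]
\end{theorem}

We prove it over the next two subsections. The support of $v$ enters only through
\begin{equation}\label{eq:sum}
\sum_{\gamma\in\Gamma}\ip{\gamma v}{v}=\Big(\sum_xv(x)\Big)^2\le\frac N2\|v\|^2,
\end{equation}
in which every term on the left is non-negative. In particular, the set $V=\{\gamma:\ip{\gamma v}{v}\ge\frac34\|v\|^2\}$ has at most $N$ elements.

\subsection{An extremal distribution}

Identify $\Gamma^k$ with $\Hom(F_k,\Gamma)$, so that $\SAut(F_k)$ acts on it by precomposition. Tuples in one orbit generate the same subgroup. Given a distribution $P$ on $\cT$, draw $g$ from $P$ and let $g'$ be a uniform element of the orbit of $g$. Write $P'$ for the law of $g'$, and $\mu_P$ for the law of $g'_1$. The measure $P'$ is invariant, and $\mu_P$ is supported on $V$.

For any $i\ne j$, some element of $\SAut(F_k)$ sends $(a_1,a_2)$ to $(a_i,a_j)$. Others send $a_1$ to $a_1^{-1}$ or to $a_1^{-1}a_2$. In each case the determinant can be corrected by inverting the image of $a_3$. It follows that, even conditionally on the orbit,
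\begin{itemize}
\item all pairs $(g_i',g_j')$ with $i\ne j$ have the same law, and
\item the elements $g_i'$, $(g_1')^{-1}$ and $(g_1')^{-1}g_2'$ have the same law.
\end{itemize}

Choose $P$ to maximize the continuous function
\[
\Psi(P)=\Ent(P)-\frac k2\Ent(\mu_P)
\]
over the distributions on $\cT$, and write $\mu=\mu_P$.

\begin{claim}[Large support]\label{clm:support}
We have $|\supp P|\ge\rho^2N^k$.
\end{claim}

\begin{proof}
Comparison with the uniform distribution on $\cT$ gives
\[
\Psi(P)\ge\log(\rho N^k)-\frac k2\log N=\log\rho+\frac k2\log N .
\]
Spreading mass uniformly over each orbit cannot lower entropy, so $\Ent(P)\le\Ent(P')\le k\Ent(\mu)$. Hence $\Psi(P)\le\frac12\Ent(P)$, and $\Ent(P)\ge\log(\rho^2N^k)$.
\end{proof}

\begin{claim}[Second variation]\label{clm:second}
Let $\Phi$ be a real function on $\Gamma^k$ that is constant on orbits and has $\E\Phi(g')=0$. Then
\[
\E\big[\E[\Phi(g')\mid g_1']^2\big]\le\frac2k\,\E\,\Phi(g')^2 .
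\]
\end{claim}

\begin{proof}
For small $|t|$, the measure $P_t=(1+t\Phi)P$ is a distribution on $\cT$. Since $\Phi$ is constant on orbits, $P_t'=(1+t\Phi)P'$. Hence $\mu_{P_t}=(1+t\bar\Phi)\mu$, where $\bar\Phi(\gamma)=\E[\Phi(g')\mid g_1'=\gamma]$. The second derivatives of $\Ent(P_t)$ and $\Ent(\mu_{P_t})$ at $t=0$ are $-\E\Phi^2$ and $-\E\bar\Phi^2$. As $\Psi(P_t)$ is maximal at $t=0$, we get $-\E\Phi^2+\frac k2\E\bar\Phi^2\le0$.
\end{proof}

\subsection{A spectral gap}

\begin{lemma}[Two entries are weakly correlated]\label{lem:link}
If $h:\Gamma\to\mathbb R$ has $\E_\mu h=0$, then $\E[h(g_1')h(g_2')]\le\frac13\E_\mu h^2$.
\end{lemma}

\begin{proof}
Norms in this proof are taken in $L^2(P')$. Put $\sigma^2=\E_\mu h^2$ and $\beta=\E[h(g_1')h(g_2')]$, so that $\beta\le\sigma^2$. The function $\bar h(g')=\frac1k\sum_ih(g_i')$ satisfies
\[
\|\bar h\|^2=\frac{\sigma^2}k+\Big(1-\frac1k\Big)\beta\ge\beta .
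\]
Let $\Phi$ be the average of $\bar h$ over orbits, which is its orthogonal projection onto the invariant functions. We bound $\Phi$ and $\bar h-\Phi$ separately.

The function $\Phi$ is also the orbit average of $h(g_1')$, and it has mean zero. By Cauchy--Schwarz and Claim~\ref{clm:second},
\[
\|\Phi\|^2=\E[\Phi(g')h(g_1')]=\E\big[\E[\Phi(g')\mid g_1']\,h(g_1')\big]\le\sqrt{2/k}\,\|\Phi\|\,\sigma .
\]
Thus $\|\Phi\|^2\le2\sigma^2/k$.

The function $\bar h-\Phi$ lies in a representation of $\SAut(F_k)$ with no non-zero invariant vector. A transvection changes one entry of $g'$, and both the old and the new entry have law $\mu$. So it moves $\bar h-\Phi$ by at most $2\sigma/k$. Theorem~\ref{thm:kkn} gives $\|\bar h-\Phi\|^2\le4\sigma^2/(c_0^2k)$.

Altogether $\beta\le(2+4/c_0^2)\sigma^2/k\le\sigma^2/3$, by the choice of $k$.
\end{proof}

Let $T=\E_{\ell\sim\mu}\,\ell$, acting on real functions on $\Gamma$. It is self-adjoint because $\mu$ is symmetric. The next argument is \.Zuk's~\cite{Zuk}.

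\begin{lemma}\label{lem:gap}
Every eigenvalue of $T$ is either equal to $1$ or at most $1/2$.
\end{lemma}

\begin{proof}
Let $Tu=\lambda u$ with $\|u\|=1$; note that $\lambda\le1$. For each $\gamma\in\Gamma$, apply Lemma~\ref{lem:link} to $h(\ell)=(\ell u)(\gamma)-(Tu)(\gamma)$. Summing over $\gamma$ gives
\[
\E\ip{g_1'u}{g_2'u}-\lambda^2\le\tfrac13(1-\lambda^2).
\]
Since $(g_1')^{-1}g_2'$ has law $\mu$, the expectation equals $\ip u{Tu}=\lambda$. So $\lambda(1-\lambda)\le\frac13(1+\lambda)(1-\lambda)$, which forces $\lambda=1$ or $\lambda\le1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:glue}]
Let $U$ be generated by $\supp\mu$. Every tuple in $\supp P$ also lies in $\supp P'$, so its entries lie in $U$. Claim~\ref{clm:support} therefore gives $|\cT\cap U^k|\ge\rho^2N^k$.

The vectors fixed by $T$ are exactly those fixed by $U$. The projection onto them is $\Pi=|U|^{-1}\sum_{\gamma\in U}\gamma$. As $\supp\mu\subseteq V$, Lemma~\ref{lem:gap} gives
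\[
\tfrac34\|v\|^2\le\ip{Tv}{v}\le\|\Pi v\|^2+\tfrac12\big(\|v\|^2-\|\Pi v\|^2\big).
\]
So $\|\Pi v\|^2\ge\frac12\|v\|^2$. On the other hand, \eqref{eq:sum} gives $\|\Pi v\|^2=\ip{\Pi v}{v}\le N\|v\|^2/(2|U|)$. Hence $|U|\le N$.
\end{proof}

\subsection{Analysis of the test}

\begin{theorem}[List form of Theorem~\ref{thm:main}]\label{thm:list}
There is an absolute constant $C$ with the following property. Let $f:G\to H$, let $0<\eta\le1/2$, and put $M=\exp(\eta^{-C})$. Then there is a set $\cU$ of at most $M$ subgroups of $G\times H$ such that:
\begin{enumerate}
\item each $U\in\cU$ is an $M$-virtual homomorphism with $|U|\le\eta^{-C}n$ and $|U\cap X|\ge n/M$;
\item with probability at most $\eta$, the test accepts and no $U\in\cU$ contains all of $\hat x_1,\dots,\hat x_k$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose $\cT\subseteq X^k$ satisfies $\Pr[\text{accept and }g\in\cT]\ge\eta$. Apply Lemmas~\ref{lem:small} and~\ref{lem:vector}. Then apply Theorem~\ref{thm:glue} to $\cT_2$, with $N=64K^7n$ and $\rho\ge\exp(-K^{O(1)})$. For an absolute constant $C_1$, we obtain a subgroup $U$ with
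\[
|U|\le\eta^{-C_1}n\qquad\text{and}\qquad|\cT\cap U^k|\ge\exp(-\eta^{-C_1})n^k .
\]
In particular $|\pi(U)|\ge|U\cap X|\ge\exp(-\eta^{-C_1})n$. Also $|U\cap\ker\pi|=|U|/|\pi(U)|\le\exp(2\eta^{-C_1})$. So $U$ satisfies (1) with $C=C_1+1$.

Start with $\cT=X^k$ and $\cU=\emptyset$. As long as the hypothesis on $\cT$ holds, add such a $U$ to $\cU$ and delete $U^k$ from $\cT$. Each step deletes at least $n^k/M$ tuples. So the process stops within $M$ steps, and then (2) holds.
\end{proof}

Theorem~\ref{thm:main} follows on taking $\eta=\delta/2$, since (2) then forces $\cU\ne\emptyset$.

\section{Groups without Small Primes}\label{sec:primes}

\begin{lemma}\label{lem:coprime}
Suppose that $|G|$ has no prime factor below $p$, and let $U$ be an $M$-virtual homomorphism with $M<p$. Then there is $\phi\in\Hom(G,H)$ whose graph contains every subgroup of $U$ of order dividing $|G|$.
\end{lemma}

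\begin{proof}
The index of $\pi(U)$ divides $|G|$ and is less than $p$, so $\pi(U)=G$. The normal subgroup $U_1=U\cap\ker\pi$ has order less than $p$, which is coprime to $|G|$. By the Schur--Zassenhaus theorem it has a complement $U_0$, and $U_0$ is the graph of some $\phi\in\Hom(G,H)$.

The conjugation orbits of $U_0$ on $U_1$ have sizes that divide $|G|$ and are less than $p$. So they are trivial, and $U=U_0\times U_1$. A subgroup of order dividing $|G|$ projects trivially to $U_1$, so it lies in $U_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
We may assume that $p$ is large. Choose $\eta=\eta(p)$, tending to $0$ as $p\to\infty$, so that $M=\exp(\eta^{-C})$ satisfies $M^2\le\eta p$. Apply Theorem~\ref{thm:list}. Let $\phi_1,\dots,\phi_t$, with $t\le M$, be the distinct homomorphisms that Lemma~\ref{lem:coprime} assigns to the members of $\cU$. Put $\alpha_j=\agr(f,\phi_j)$.

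In an accepting run, $|\Lambda_g|$ divides $|G|$. If also $g\in U^k$ for some $U\in\cU$, then $f$ agrees with one $\phi_j$ at all of $x_1,\dots,x_k$. Hence
\[
\sum_j\alpha_j^k\ge\delta-\eta .
\]
Two distinct homomorphisms agree on a proper subgroup, which has density at most $1/p$. So $\sum_j\alpha_j\le1+M^2/p\le1+\eta$. If $\delta>2\eta$, it follows that
\[
\max_j\alpha_j^{k-1}\ge\frac{\delta-\eta}{1+\eta}\ge\delta-2\eta .
\]
In all cases, some homomorphism has agreement at least $\delta^{1/(k-1)}-(2\eta)^{1/(k-1)}$ with $f$.
\end{proof}

\section{Characterizing the Testable Families}\label{sec:char}

We begin by disposing of the difference between homomorphisms and affine homomorphisms in the completeness condition.

\begin{claim}\label{clm:affine}
Suppose a $q$-query test accepts all homomorphisms, and that acceptance with probability at least $\delta$ implies agreement $\ep(\delta)$ with an affine homomorphism. Then $\aHom(G,H)$ is $(q+1,\delta,\ep(\delta))$-testable.
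\end{claim}

\begin{proof}
Run the test on $f'(x)=f(x)f(1)^{-1}$. If $f$ is affine, then $f'$ is a homomorphism. If $\psi$ is affine, then so is $\psi\cdot f(1)$, and $\agr(f,\psi\cdot f(1))=\agr(f',\psi)$.
\end{proof}

The next two lemmas together prove Theorem~\ref{thm:char}.

\begin{lemma}[Necessity]\label{lem:nec}
Suppose $\aHom(G,H)$ is $(q,\delta,\ep(\delta))$-testable. Then the query distribution $\cD$ of the test satisfies $(\ast)$, with $\ep'$ depending only on $q$ and $\ep$.
\end{lemma}

\begin{proof}
Let $U$ and $W$ be as in $(\ast)$, with fitting probability at least $1/M$. Add at most $M$ left cosets of $U$ to $W$, to get a set $W'$ with $\pi(W')=G$. Each fibre of $W'$ over $G$ has at most $2M^2$ points. Choose $f$ at random by picking one point from each fibre, uniformly and independently.

If a query tuple fits $W$, witnessed by $\psi$, then $f$ agrees with $\psi$ on that tuple with probability at least $(2M^2)^{-q}$. When this happens the test accepts, by completeness. So some $f$ with graph in $W'$ is accepted with probability at least $\delta=M^{-1}(2M^2)^{-q}$.

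By soundness, $f$ has agreement $\ep(\delta)$ with some map $x\mapsto\phi(x)h$. The graph of this map meets one left coset of $U$ in at least $\ep(\delta)n/(2M)$ points. For two such points, lying above $x$ and $x'$, we get
\[
\big(x^{-1}x',\ h^{-1}\phi(x^{-1}x')h\big)\in U .
\]
Fixing $x$ and varying $x'$, we see that the homomorphism $h^{-1}\phi h$ makes $U$ $\frac{\ep(\delta)}{2M}$-roundable.
\end{proof}

For the converse we read each query of $\cD$ by self-correction. Copies of $\Test$ force all the points used for this into commensurable subgroups.

\begin{tcolorbox}[colframe=teal,colback=white,title={$\mathsf{Test\_Combined}(f,\cD)$}]
\begin{itemize}
\item Sample $(z_1,\dots,z_q)\sim\cD$ and a uniform $p_0\in G$. Put $p_i=z_ip_0$ for $i\in[q]$.
\item For $j=0,\dots,q$, run $\Test(f)$ with $x_1=p_j$. Use the same $x_2,\dots,x_k$ in all runs, and fresh randomness otherwise.
\item Accept if every run accepts and some $\phi\in\Hom(G,H)$ satisfies $\phi(z_i)=f(p_i)f(p_0)^{-1}$ for all $i\in[q]$.
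\end{itemize}
\end{tcolorbox}

\begin{lemma}[Sufficiency]\label{lem:suf}
Suppose a distribution $\cD$ on $G^q$ satisfies $(\ast)$. Then $\aHom(G,H)$ is testable with $(q+1)(3k+4)+1$ queries and a positive soundness function that depends only on $q$ and $\ep'$.
\end{lemma}

\begin{proof}
The combined test accepts all homomorphisms. By Claim~\ref{clm:affine}, it suffices to show that a function $f$ accepted with probability at least $\delta$ agrees well with an affine homomorphism.

Apply Theorem~\ref{thm:list} with $\eta=\delta/(2(q+1))$, obtaining $\cU$ and $M$. Each of the $q+1$ runs is distributed exactly as $\Test$. So with probability at least $\delta/2$, the combined test accepts and, for each $j$, some member of $\cU$ contains both $\hat p_j$ and $\hat x_2$. We can therefore fix $U_0,\dots,U_q\in\cU$ for which the event
\[
\text{the combined test accepts, and }\hat p_j,\hat x_2\in U_j\text{ for }j=0,\dots,q
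\]
has probability at least $\delta'=\delta/(2M^{q+1})$.

Since $x_2$ is uniform, $|U_i\cap U_0|\ge\delta'n$ for each $i$. As $|U_i|\le Mn$, the set $U_iU_0$ is a union of at most $M/\delta'$ left cosets of $U_0$. Put $W=\bigcup_{i=1}^qU_iU_0$. On the event above,
\[
(z_i,\phi(z_i))=\hat p_i\,\hat p_0^{\,-1}\in W\qquad(i\in[q]),
\]
so $(z_1,\dots,z_q)$ fits $W$. By $(\ast)$, the subgroup $U_0$ is $\ep_0$-roundable, where $\ep_0=\ep'(\lceil qM/\delta'\rceil)$.

Let $\phi_0$ witness this, and let $R$ be the intersection of its graph with $U_0$. Then $R$ is a subgroup of index at most $M/\ep_0$ in $U_0$. Since $|U_0\cap X|\ge n/M$, some right coset $R(a,b)$ contains at least $\ep_0n/M^2$ points of $X$. This coset lies in the graph of the affine homomorphism $x\mapsto\phi_0(x)\phi_0(a)^{-1}b$. So $f$ has agreement at least $\ep_0/M^2$ with it.
\end{proof}

\section{Direct Powers}\label{sec:powers}

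In this section $G=Q^d$. For $I\subseteq[d]$, write $Q^I$ for the product of the factors indexed by $I$.

\begin{claim}\label{clm:factors}
If $Q$ is perfect, then every subgroup of index at most $t$ in $G$ contains some $Q^I$ with $|I|\ge d-\log_2(t!)$.
\end{claim}

\begin{proof}
The normal core $G_0$ of the subgroup has index at most $t!$. The images of the factors in $G/G_0$ are perfect and commute pairwise. An image contained in the product of the others would commute with itself, and so would be trivial. Hence, if $j$ of the images are non-trivial, then $|G/G_0|\ge2^j$.
\end{proof}

\subsection{Perfect groups with trivial multiplier}

\begin{lemma}\label{lem:round}
If $Q$ is perfect with trivial Schur multiplier, then every $M$-virtual homomorphism $U\le G\times H$ is $\ep$-roundable, for some $\ep>0$ depending only on $M$ and $Q$.
\end{lemma}

\begin{proof}
Let $U'$ be the centralizer of $U\cap\ker\pi$ in $U$. It has index at most $M!$ in $U$, so $\pi(U')$ has index at most $M\cdot M!$ in $G$. By Claim~\ref{clm:factors}, $\pi(U')$ contains $Q^I$ with $d-|I|$ bounded in terms of $M$.

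The preimage of $Q^I$ in $U'$ is a central extension of $Q^I$, and it splits by Fact~\ref{fact:central}. A splitting is the graph of a homomorphism $Q^I\to H$. Compose this with the projection $G\to Q^I$. The graph of the resulting homomorphism meets $U$ in at least $|Q|^{|I|-d}n$ points.
\end{proof}

For such $Q$, every distribution satisfies $(\ast)$. Theorem~\ref{thm:char} therefore gives the positive half of Theorem~\ref{thm:powers}.

\subsection{All other groups}

We use a family of normalized cocycles $\omega_\lambda:G\times G\to\F_p$, depending linearly on a vector $\lambda$ over $\F_p$. Write $x(i)$ for the $i$th coordinate of $x\in G$.

\begin{itemize}
\item \emph{Case 1: $Q$ is not perfect.} Take a surjective homomorphism $\chi:Q\to\F_p$ for some prime $p$, and put
\[
\omega_\lambda(x,y)=\sum_{i<j}\lambda_{ij}\,\chi(x(i))\,\chi(y(j)).
\]
\item \emph{Case 2: $Q$ is perfect and a prime $p$ divides $|H_2(Q)|$.} By Fact~\ref{fact:central}, there is a normalized cocycle $\omega:Q\times Q\to\F_p$ that is not a coboundary. Put
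\[
\omega_\lambda(x,y)=\sum_i\lambda_i\,\omega(x(i),y(i)).
\]
\end{itemize}

Let $E_\lambda$ be the central extension of $G$ defined by $\omega_\lambda$, and let $H=\prod_\lambda E_\lambda$. Regard each $E_\lambda$ as a subgroup of $H$. Then
\[
U_\lambda=\{(x,(x,s)):(x,s)\in E_\lambda\}\le G\times H
\]
is a $p$-virtual homomorphism, isomorphic to $E_\lambda$.

\begin{claim}\label{clm:fit}
There is an integer $b$, depending only on $Q$, $p$ and $q$, such that every tuple in $G^q$ fits $U_\lambda$ for at least a $1/b$ fraction of the $\lambda$.
\end{claim}

\begin{proof}
Partition $[d]$ according to the value of $(z_1(i),\dots,z_q(i))\in Q^q$. Let $\Delta\le G$ consist of the elements that are constant on each class. It contains every $z_j$ and has order at most $|Q|^{|Q|^q}$. Copying one chosen coordinate across each class defines a homomorphism $\theta:G\to\Delta$ that is the identity on $\Delta$.

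If $\omega_\lambda$ vanishes on $\Delta\times\Delta$, then $x\mapsto(\theta(x),0)$ is a homomorphism $G\to E_\lambda\le H$. It shows that the tuple fits $U_\lambda$. This vanishing amounts to at most $|\Delta|^2$ homogeneous linear conditions on $\lambda$.
\end{proof}

\begin{claim}\label{clm:noround}
For fixed $\ep>0$, the fraction of $\lambda$ for which $U_\lambda$ is $\ep$-roundable tends to $0$ as $d\to\infty$.
\end{claim}

\begin{proof}
Suppose $U_\lambda$ is $\ep$-roundable. The intersection of $U_\lambda$ with the graph of the witness is a subgroup on which $\pi$ is injective. So $E_\lambda$ splits over a subgroup $G_0\le G$ of index at most $1/\ep$.

In Case 1, choose $a\in Q$ with $\chi(a)=1$, and put $A=G_0\cap\langle a\rangle^d$. This group is abelian and the extension splits over it, so $\omega_\lambda(x,y)=\omega_\lambda(y,x)$ for all $x,y\in A$. Applying $\chi$ to each coordinate maps $A$ onto a subspace of $\F_p^d$ of index at most $1/\ep$. The alternating form with upper triangle $\lambda$ vanishes on this subspace, so its rank is at most $2\log_p(1/\ep)$. Only $p^{O_\ep(d)}$ of the $p^{d(d-1)/2}$ alternating forms have such a small rank.

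In Case 2, Claim~\ref{clm:factors} shows that $G_0$ contains all but $O_\ep(1)$ of the factors. If it contains the $i$th factor, then $\lambda_i\omega$ is a coboundary, so $\lambda_i=0$. Only $(pd)^{O_\ep(1)}$ of the $p^d$ vectors have so few non-zero entries.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:powers}]
The positive half was proved after Lemma~\ref{lem:round}. Suppose that $Q$ is in Case 1 or Case 2 and that the family is testable. Take $q$ and $\ep'$ from Theorem~\ref{thm:char}, and let $\cD$ be the distribution for the pair $(G,H)$ constructed above.

By Claim~\ref{clm:fit} and averaging, for at least a $1/(2b)$ fraction of the $\lambda$, a tuple from $\cD$ fits $U_\lambda$ with probability at least $1/(2b)$. Apply $(\ast)$ with $W=U_\lambda$ and $M=\max(p,2b)$. Each of these $U_\lambda$ is then $\ep'(M)$-roundable. Since $b$ and $M$ do not depend on $d$, this contradicts Claim~\ref{clm:noround} for large $d$.

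Finally, by Claim~\ref{clm:affine}, tests for $\Hom(Q^d,H)$ would give tests for $\aHom(Q^d,H)$ with one more query. So they do not exist either.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BBW} L.~Babai, T.~Black and A.~Wuu. List-decoding homomorphism codes with arbitrary codomains. arXiv:1806.02969, 2018.

\bibitem{BCLR} M.~Ben-Or, D.~Coppersmith, M.~Luby and R.~Rubinfeld. Non-abelian homomorphism testing, and distributions close to their self-convolutions. \emph{Random Structures \& Algorithms} 32(1):49--70, 2008.

\bibitem{BLR} M.~Blum, M.~Luby and R.~Rubinfeld. Self-testing/correcting with applications to numerical problems. In \emph{STOC}, pages 73--83, 1990.

\bibitem{BGT} E.~Breuillard, B.~Green and T.~Tao. The structure of approximate groups. \emph{Publ. Math. IH\'ES} 116:115--221, 2012.

\bibitem{Brown} K.~S. Brown. \emph{Cohomology of Groups}. Graduate Texts in Mathematics 87, Springer, 1982.

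\bibitem{CS} E.~Croot and O.~Sisask. A probabilistic technique for finding almost-periods of convolutions. \emph{Geom. Funct. Anal.} 20:1367--1396, 2010.

\bibitem{Gowers} W.~T. Gowers. A new proof of Szemer\'edi's theorem for arithmetic progressions of length four. \emph{Geom. Funct. Anal.} 8:529--551, 1998.

\bibitem{GGMT} W.~T. Gowers, B.~Green, F.~Manners and T.~Tao. On a conjecture of Marton. arXiv:2311.05762, 2023.

\bibitem{GGMT2} W.~T. Gowers, B.~Green, F.~Manners and T.~Tao. Marton's conjecture in abelian groups with bounded torsion. arXiv:2404.02244, 2024.

\bibitem{GH} W.~T. Gowers and O.~Hatami. Inverse and stability theorems for approximate representations of finite groups. \emph{Sbornik: Mathematics} 208(12), 2017.

\bibitem{HW} J.~H{\aa}stad and A.~Wigderson. Simple analysis of graph tests for linearity and PCP. \emph{Random Structures \& Algorithms} 22(2):139--160, 2003.

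\bibitem{Hru} E.~Hrushovski. Stable group theory and approximate subgroups. \emph{J. Amer. Math. Soc.} 25:189--243, 2012.

\bibitem{KKN} M.~Kaluba, D.~Kielak and P.~W. Nowak. On property (T) for $\Aut(F_n)$ and $\mathrm{SL}_n(\Z)$. \emph{Ann. of Math.} 193:539--562, 2021. arXiv:1812.03456.

\bibitem{KMNR} E.~Kelman, U.~Meir, D.~Nayak and S.~Raskhodnikova. Homomorphism testing with resilience to online manipulations. arXiv:2511.23363, 2025.

\bibitem{Kiwi} M.~Kiwi. Algebraic testing and weight distributions of codes. \emph{Theoret. Comput. Sci.} 299:81--106, 2003.

\bibitem{LP} A.~Lubotzky and I.~Pak. The product replacement algorithm and Kazhdan's property (T). \emph{J. Amer. Math. Soc.} 14:347--363, 2001.

\bibitem{MR} T.~Mittal and S.~Roy. A general framework for low soundness homomorphism testing. arXiv:2509.05871, 2025.

\bibitem{Sam} A.~Samorodnitsky. Low-degree tests at large distances. In \emph{STOC}, 2007.

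\bibitem{Tao} T.~Tao. Product set estimates for non-commutative groups. \emph{Combinatorica} 28:547--594, 2008.

\bibitem{Zuk} A.~\.Zuk. Property (T) and Kazhdan constants for discrete groups. \emph{Geom. Funct. Anal.} 13:643--670, 2003.

\end{thebibliography}

\end{document}
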